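\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\CH}{CH}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\fs}{\mathfrak{s}}

\title[Rational points of wonderful compactifications]{Parametrizing the rational points of wonderful compactifications over number fields}
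\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
An adjoint semisimple group need not be a rational variety. We show that, over a number field, all its rational points are nevertheless values of a single morphism from an open subset of an affine space. The same is true for its wonderful compactification. We also prove this for all adjoint symmetric spaces, except for one series, where finitely many morphisms suffice. In particular, every complete symmetric variety over a number field has finitely many $R$-equivalence classes. The proof rests on a local--global principle, which uses the toric variety of Weyl chambers and the behaviour of flats at infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be an adjoint semisimple group over a field $k$, and let $\Gb$ be its wonderful compactification. The relative Bruhat decomposition, due to Borel and Tits for $G$ \cite{BT} and to Chen and Li for $\Gb$ \cite{CL}, describes the rational points of these varieties in terms of those of the anisotropic kernel. It leaves open how to find the rational points of an anisotropic group. We answer this question when $k$ is a number field.

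By a \emph{family} on a $k$-variety $Y$ we mean a $k$-morphism $f\colon U\to Y$, where $U$ is a nonempty open subset of an affine space. The model for our results is the following theorem.

\begin{theorem}[Colliot-Th\'el\`ene and Sansuc \cite{CTS}]
For a torus $T$ over a number field $K$, there are finitely many families $f_i\colon U_i\to T$ such that $T(K)=\bigcup_i f_i(U_i(K))$.
\end{theorem}

Such a statement implies that there are finitely many $R$-equivalence classes. It is stronger, since it also gives a bounded supply of rational curves realizing the equivalence.

For semisimple groups, the set of $R$-equivalence classes has been studied extensively. Adjoint groups are in general neither stably rational nor $R$-trivial \cite{Me}. Over a number field $K$, Gille \cite{Gi} proved that $G(K)/R$ is finite and reduced its computation to the simply connected case; see also \cite{CT}. After the work of Chernousov and Timoshenko \cite{ChT}, only anisotropic groups of type $E_6$ remained. These are covered by the proof of the Margulis--Platonov conjecture in the recent preprint \cite{OAI}, because the $R$-trivial elements form a noncentral normal subgroup. This deduction gives no bound on the curves. It also does not apply to symmetric spaces, whose rational points may form infinitely many $G(K)$-orbits. We use none of these results.

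\begin{theorem}[\S\,\ref{conclusion}]\label{introgroup}
Let $G$ be an adjoint semisimple group over a number field $K$.
\begin{enumerate}
\item There is a family $f\colon U\to G$ such that $f(U(L))=G(L)$ for every finite extension $L/K$.
\item There is a family $f\colon U\to\Gb$ such that $f(U(K))=\Gb(K)$.
\end{enumerate}
\end{theorem}

We prove this in the setting of De Concini and Procesi \cite{DP}. An \emph{adjoint symmetric space} is a subvariety $X\subset\Aut(G)$, defined over the base field, which is geometrically the $G$-conjugacy class of an involution. Its wonderful compactification $\Xb$ is called a \emph{complete symmetric variety}. An \emph{exceptional factor} of $X$ is a geometric factor which is the class of $\mathrm{diag}(1_m,-1_m)$ in $\PGL_{2m}$, with $m\geq 3$.

\begin{theorem}[\S\,\ref{conclusion}]\label{introsym}
Let $X$ be an adjoint symmetric space over a number field $K$.
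\begin{enumerate}
\item Each of the sets $X(K)$ and $\Xb(K)$ is the union of the values at $K$-points of finitely many families. In particular, $\Xb(K)/R$ is finite.
\item If $X(K)\neq\emptyset$ and $X$ has no exceptional factor, then there is a family $f\colon U\to X$ such that $f(U(L))=X(L)$ for every finite extension $L/K$.
\end{enumerate}
\end{theorem}

We do not know whether exceptional factors have to be excluded in (2).

\begin{corollary}[\S\,\ref{conclusion}]\label{introcurves}
In the situation of Theorem \ref{introsym} (2), every finite set of closed points of $X$ lies in the image of a $K$-morphism $\PP^1_K\to\Xb$. Moreover, $\Xb(K)/R$ is a point and $\CH_0(\Xb)=\ZZ$.
\end{corollary}

The families are explicit. To each $\theta\in X(K)$ we attach in \S\,\ref{families} a family $f_\theta\colon U_\theta\to X$ built from norm maps of tori. The main step is the following local--global principle, which has no exceptions.

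\begin{theorem}[\S\,\ref{mainproof}]\label{hasse}
A point $y\in X(K)$ belongs to $f_\theta(U_\theta(K))$ if and only if it belongs to $f_\theta(U_\theta(K_v))$ for every place $v$ of $K$.
\end{theorem}

Here is the idea. A general point $y$ is joined to $\theta$ by a unique flat, which is a torus. We move $y$ by an element of $G(K)$ so that it becomes $R$-equivalent to $\theta$ inside the flat, over every completion. The moving element has denominators at primes that we cannot prescribe, and these primes are controlled by the boundary of $\Xb$. We conclude by showing that $R$-equivalence on a generic flat satisfies the Hasse principle.

Three ideas come from earlier work. Klyachko \cite{Kl} used the fan of Weyl chambers to study the arithmetic of generic tori. Forcing a torus to be generic by local conditions is a device of Prasad and Rapinchuk \cite{PrR}. Lemma \ref{sieve} is a standard step of the fibration method, as in \cite{Sk}.

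\subsection{Conventions and notation}
All base fields have characteristic zero, and $K$ is always a number field. A \emph{$p$-adic field} is a finite extension of $\mathbb{Q}_p$. An \emph{involution} is an automorphism whose square is the identity. Two $k$-points of a variety are \emph{$R$-equivalent} if they are joined by a chain of $k$-rational maps from $\PP^1_k$. A point of an algebraic group is \emph{$R$-trivial} if it is $R$-equivalent to $1$. A torus is \emph{quasi-trivial} if the Galois group permutes a basis of its character lattice.

\section{Wonderful compactification}

This section recalls the geometry of symmetric spaces over a field $k$. We then show that the flat through a general point has a limit at infinity.

\subsection{Symmetric spaces}\label{setup}
Let $X\subset\Aut(G)$ be an adjoint symmetric space. We view $G$ as a subgroup of $\Aut(G)$ and write $g*y=gyg^{-1}$ for its action on $X$. An adjoint group $G_0$ is itself a symmetric space: take $G=G_0\times G_0$ and the class of the involution exchanging the factors.

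Fix $\theta\in X(k)$. Let $H=(G^\theta)^\circ$, and let $\fs\subset\Lie(G)$ be the $(-1)$-eigenspace of $\theta$. If $y=g*\theta$, then $y=s\theta$ with $s=g\,\theta(g)^{-1}\in G$. A torus is \emph{$\theta$-split} if $\theta$ acts on it by inversion. A \emph{flat} is a $\theta$-split torus $A$ which is maximal over $\kb$. We have $A\theta\subset X$. The following facts hold over $\kb$; see \cite{Ri}.
\begin{enumerate}
\item[(S1)] All flats are conjugate under $H$, and every semisimple element of the form $g\,\theta(g)^{-1}$ lies in a flat. This holds for an involution of any connected reductive group.
\item[(S2)] The nonzero weights of a flat $A$ on $\Lie(G)$ form a possibly non-reduced root system $\Phi$, with Weyl group $W=N_H(A)/Z_H(A)$. As $G$ is adjoint, a base $\Delta$ of $\Phi$ is a basis of $X^*(A)$.
\item[(S3)] The map $a\mapsto a\theta$ identifies $A/W$ with $B=X/\!/H$. All fibres of the quotient map $\chi\colon X\to B$ have dimension $\dim X-\dim A$.
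\end{enumerate}

A point of $X$ is \emph{regular} if it is geometrically of the form $s\theta$, where $s$ lies in a flat $A$ and $\alpha(s)\neq1$ for all $\alpha\in\Phi$. Then $Z_G(s)^\circ=Z_G(A)$, so $A$ is the only flat containing $s$. We call it the flat of the point; it is defined over any field of definition of the point. A computation on root spaces shows that
\begin{equation}\label{smooth}
H\times A\to X,\qquad (h,s)\mapsto h*(s\theta)
\end{equation}
is smooth wherever $s\theta$ is regular. Hence the regular points form a dense open subset.

Similarly, a general $\xi\in\fs$ lies in the Lie algebra of a unique flat $A_\xi$. The map
\begin{equation}\label{cover}
H/Z_H(A)\times\Lie(A)\to\fs
\end{equation}
is a $W$-torsor over the open set of conjugates of elements on which no root vanishes.

\subsection{The boundary}
The wonderful compactification $\Xb$ is a smooth projective $G$-variety with finitely many orbits, exactly one of which is closed. It is defined over $k$ by Galois descent. We need two of its properties over $\kb$ \cite[\S\S\,2--5]{DP}.
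\begin{enumerate}
\item[(W1)] The map $a\mapsto a\theta$ extends along $(\alpha)_{\alpha\in\Delta}\colon A\hookrightarrow\Aff^\Delta$ to an embedding $\Aff^\Delta\to\Xb$. The origin $b$ lies in the closed orbit, and $T_b\Aff^\Delta$ is a complement to the tangent space of that orbit. The stabilizer of $b$ is a parabolic subgroup $Q$ opposite to $\theta(Q)$, with $Q\cap\theta(Q)=Z_G(A)$.
\item[(W2)] Let $z\in\Xb$, and let $Q$ be the normalizer of the unipotent radical of the stabilizer of $z$. Then $Q$ is parabolic, and the orbit of $z$ fibres over $G/Q$. The radical $\mathscr{R}(Q)$ acts trivially on the fibre through $z$, which is an adjoint symmetric space of $Q/\mathscr{R}(Q)$. Any cocharacter whose nonpositive weight spaces sum to $\Lie(Q)$ acts with positive weights on the normal space to the orbit at $z$.
\end{enumerate}
If $z$ is a $k$-point, then the objects in (W2) are defined over $k$. Here we use that an involution is determined by its fixed Lie algebra.

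\subsection{Flats at infinity}
Let $\mathcal{A}\cong H/N_H(A)$ be the variety of flats. Sending a regular point to its flat gives a rational map $\Xb\dashrightarrow\mathcal{A}$. Let $\Xb^\circ$ be its domain of definition.

\begin{lemma}\label{infinity}
The open set $\Xb^\circ$ contains the regular points and meets every $G$-orbit of $\Xb_{\kb}$.
\end{lemma}

\begin{proof}
The domain of definition of a rational map commutes with smooth pullback. The first assertion therefore follows from \eqref{smooth}. For the second, consider the action map
\[
\psi\colon H/Z_H(A)\times\Aff^\Delta\to\Xb .
\]
With $Q$ as in (W1), we have $\Lie(H)+\Lie(Q)=\Lie(G)$ and $H\cap Q=Z_H(A)$. Hence $\psi$ is \'etale at $(1,b)$. The pullback of our rational map by $\psi$ is the projection to $H/N_H(A)$, which is a morphism. Thus $b\in\Xb^\circ$. Finally, $b$ lies in the closure of every orbit.
\end{proof}

\section{\texorpdfstring{$R$}{R}-equivalence on flats}

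In this section we construct the families $f_\theta$ and prove the Hasse principle for generic flats.

\subsection{Tori}\label{tori}
Let $T$ be a $k$-torus, and let $1\to S\to P\to T\to1$ be an exact sequence with $P$ quasi-trivial and $S$ flasque. We use the following results; see \cite{CTS} and \cite{Vo}.
\begin{enumerate}
\item[(T1)] The subgroup $RT(k)$ of $R$-trivial points is the image of $P(k)$. Thus $T(k)/R=H^1(k,S)$. If $k$ is a local field, $RT(k)$ is open in $T(k)$.
\item[(T2)] We have $RT(k)=T(k)$ if $T$ is rational or is split by a cyclic extension. Tori of dimension at most $2$ are rational.
\item[(T3)] If $T\to T'$ is surjective with quasi-trivial kernel, then $RT(k)$ is the preimage of $RT'(k)$.
\end{enumerate}
Assertion (T3) follows from (T1), since a homomorphism from a quasi-trivial torus to $T'$ lifts to $T$.

Let $A$ be a flat over $k$. By (S2), the Weyl chambers form a smooth complete fan in $X_*(A)$. Let $\Xi$ be the set of primitive generators of its rays, and let $P_A$ be the quasi-trivial torus with cocharacter lattice $\ZZ[\Xi]$. We obtain an exact sequence
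\[
1\to S_A\to P_A\to A\to1 .
\]
The lattice $X^*(S_A)$ is the Picard group of the toric variety of the fan, so $S_A$ is flasque \cite{CTS}.

\subsection{Construction of the families}\label{families}

\begin{definition}
Let $F/k$ be a field extension. A \emph{$\theta$-norm} over $F$ is an element of $RA(F)$ for some flat $A$ over $F$. A \emph{norm} in $G(F)$ is an element of $RT(F)$ for some maximal $F$-torus $T\subset G$.
\end{definition}

\begin{lemma}\label{norms}
There are families $\nu_\theta\colon V_\theta\to G$ and $\nu\colon V\to G$ whose values at $F$-points are exactly the $\theta$-norms and the norms, respectively, for every $F/k$. The morphism $\nu$ is dominant.
\end{lemma}

\begin{proof}
Let $\kappa$ be the Killing form. For general $\xi\in\fs$ and $\lambda\in\Xi\subset X_*(A_\xi)$, put $z_\lambda=\kappa(\xi,d\lambda(1))$. Since $\kappa$ is nondegenerate on the Lie algebra of a flat, the $z_\lambda$ are pairwise distinct for general $\xi$. Let $\fs^\circ$ be the open set where this holds and no root vanishes.

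Let $V_\theta$ be the set of pairs $(\xi,p)$, where $\xi\in\fs^\circ$ and $p$ is a polynomial of degree less than $|\Xi|$ which vanishes at no $z_\lambda$. It is open in an affine space. Define
\[
\nu_\theta(\xi,p)=\prod_{\lambda\in\Xi}\lambda\bigl(p(z_\lambda)\bigr)\in A_\xi .
\]
After pullback by \eqref{cover} this is a $W$-invariant morphism. It is also Galois equivariant, so $\nu_\theta$ is a $k$-morphism.

For fixed $\xi\in\fs^\circ(F)$, interpolation identifies the variety of polynomials $p$ with $P_{A_\xi}$. Every flat over $F$ is of the form $A_\xi$, because $F$ is infinite. The assertion on $\nu_\theta$ now follows from (T1).

To obtain $\nu$, apply this to the involution exchanging the factors of $G\times G$, whose flats are the tori $\{(t,t^{-1}):t\in T\}$, and project to the first factor. Over $\kb$ every semisimple element is a norm, so $\nu$ is dominant.
\end{proof}

We put $U_\theta=V^4\times V_\theta$ and define
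\begin{equation}\label{ftheta}
f_\theta(w_1,w_2,w_3,w_4,w')=\bigl(\nu(w_1)\nu(w_2)\nu(w_3)\nu(w_4)\bigr)*\bigl(\nu_\theta(w')\,\theta\bigr).
\end{equation}
This construction commutes with extension of the base field.

\subsection{Generic flats}

\begin{proposition}\label{generic}
Let $A$ be a flat over $K$. Suppose that the image $\Gamma$ of $\Gal(\Kb/K)$ in $\Aut(X_*(A))$ contains $W$. If $s\in A(K)$ lies in $RA(K_v)$ for every place $v$, then $s\in RA(K)$.
\end{proposition}

\begin{proof}
By (T1), we must show that $H^1(K,S_A)\to\prod_vH^1(K_v,S_A)$ is injective. By Tate--Nakayama duality \cite[\S\,6.3]{PR}, its kernel is dual to the kernel of
\[
H^2(\Gamma,X^*(S_A))\to\prod_vH^2(\Gamma_v,X^*(S_A)),
\]
where the $\Gamma_v$ are the decomposition groups. By the Chebotarev theorem, these include all cyclic subgroups up to conjugacy. Put $Y=X_*(S_A)$. The group $H^2(\Gamma,X^*(S_A))$ is dual to $H_1(\Gamma,Y)$, and restriction is dual to corestriction. So it suffices to show that $H_1(\Gamma,Y)$ is generated by corestrictions from cyclic subgroups.

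By Poincar\'e duality, $Y$ is the Chow group of $1$-cycles on the toric variety of the Weyl fan. This group is generated by the invariant curves, and the relations are the divisors of characters on the invariant surfaces \cite{FS}. Thus we have an exact sequence of $\Gamma$-modules
\[
0\to N\to\Pi\to Y\to0 .
\]
Here $\Pi$ is the permutation module on the cones of codimension one. The module $N$ is generated by the images of the lattices $M_\sigma=\sigma^\perp\cap X^*(A)$, where $\sigma$ runs over the cones of codimension two. For every subgroup $C\subset\Gamma$ we get an exact sequence
\[
H_1(C,\Pi)\to H_1(C,Y)\xrightarrow{\ \partial\ }N_C\to\Pi_C .
\]

Let $\sigma$ have codimension two. Its stabilizer in $W$ is a reflection group of rank two. Let $C\subset\Gamma$ be generated by a nontrivial rotation in this stabilizer. Then $M_\sigma^C=0$, so $(M_\sigma)_C$ is finite. Since $\Pi_C$ is torsion free, the image of $M_\sigma$ in $N_C$ lies in $\partial H_1(C,Y)$. Letting $\sigma$ vary, we see that the corestrictions from cyclic subgroups generate a subgroup of $H_1(\Gamma,Y)$ which maps onto $N_\Gamma$.

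It remains to treat the image of $H_1(\Gamma,\Pi)$. By Shapiro's lemma, $H_1(\Gamma,\Pi)$ is a direct sum of abelianizations of subgroups of $\Gamma$. It is therefore generated by corestrictions from cyclic subgroups.
\end{proof}

\section{Local fields}

We now study the values of $f_\theta$ over a local field $F$. We use Kneser's theorem that an anisotropic absolutely simple adjoint group over a $p$-adic field is $\PGL_1(D)$ for a central division algebra $D$ \cite[Theorem 6.5]{PR}. We also use that the centre of a Levi subgroup of a parabolic $F$-subgroup of $G$ is a quasi-trivial torus, which holds because $G$ is adjoint.

\subsection{Groups}

\begin{proposition}\label{three}
Every element of $G(F)$ is a product of three norms.
\end{proposition}

\begin{proof}
If $F$ is archimedean, every regular semisimple element is a norm by (T2), and every element is a product of two such elements.

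Let $F$ be $p$-adic. Choose opposite minimal parabolic subgroups $MU$ and $MU^-$. The group $M/Z(M)$ is a product of Weil restrictions of groups $\PGL_1(D)$. The maximal tori of $\PGL_1(D)$ are open in projective spaces, hence rational. By (T2) and (T3), every $F$-point of a maximal torus of $M$ is a norm.

Let $g=u^-mu\in U^-(F)M(F)U(F)$. Write $m=m_1m_2$, with $m_1,m_2\in M(F)$ regular semisimple in $G$. Then $u^-m_1$ is conjugate to $m_1$ under $U^-(F)$, and $m_2u$ is conjugate to $m_2$ under $U(F)$. Hence $g$ is a product of two norms. Finally, the norms are Zariski dense. So for any $g\in G(F)$ there is a norm $n$ with $n^{-1}g\in U^-MU$.
\end{proof}

Let $\theta\in X(F)$. We denote by $\Omega(F)\subset X(F)$ the set of regular points $s\theta$ such that $s$ is a $\theta$-norm. It is open, by (T1) and \eqref{smooth}. The $G(F)$-orbits in $X(F)$ are also open, and the elements $s$ with $s\theta$ regular are dense in each $RA(F)$. Proposition \ref{three} therefore gives
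\begin{equation}\label{localimage}
f_\theta(U_\theta(F))=G(F)*\{s\theta: s\text{ a $\theta$-norm over }F\}=G(F)*\Omega(F).
\end{equation}

\subsection{Symmetric spaces}

\begin{proposition}\label{local}
Let $\theta,y\in X(F)$. We have $y\in f_\theta(U_\theta(F))$ in each of the following cases:
\begin{enumerate}
\item $y\in G(F)*\theta$;
\item $F$ is archimedean;
\item $G$ is quasi-split over $F$;
\item $X$ has no exceptional factor.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{localimage}, we may move $y$ by $G(F)$, and we must reach a point $s\theta$ with $s$ a $\theta$-norm. In case (1), take $s=1$. In case (2), move $y$ to a regular point and use (T2). We now assume that $F$ is $p$-adic and that (3) or (4) holds.

\emph{Step 1: passage to a Levi subgroup.}
Choose a torus which is maximal among those that are both $\theta$-split and $F$-split. Let $M$ be its centralizer, and put $M'=M/Z(M)$. By Helminck and Wang \cite[\S\,4]{HW}, $\theta$ acts trivially on the isotropic $F$-simple factors of $M'$. Let $\lambda$ be a cocharacter of the chosen torus with centralizer $M$, and let $Q=MU$ be the associated parabolic subgroup. It is opposite to $\theta(Q)$, so $Q*\theta$ is open in $X$.

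After moving $y$, we may assume that $y=q*\theta$ with $q\in Q(\overline{F})$. Then $y(Q)=q\,\theta(Q)\,q^{-1}$ is an $F$-subgroup opposite to $Q$. After moving $y$ by $U(F)$, we have $y(Q)=\theta(Q)$, and hence $q\in M(\overline{F})$. Thus $y=s\theta$ with $s=q\,\theta(q)^{-1}\in M(F)$. The involutions $y$ and $\theta$ induce two $F$-points of the same adjoint symmetric space of $M'$.

\emph{Step 2: the group $M'$.}
We claim that, after moving $y$ by $M(F)$, the image $s'\in M'(F)$ of $s$ lies in $RA'(F)$ for a flat $A'$ of $M'$. The map $M(F)\to M'(F)$ is onto, so this is a question about $M'$. It is compatible with products and Weil restrictions. Hence we may replace $F$ by a finite extension, and $M'$ by a factor $G'$ whose geometric simple factors are permuted transitively by $\theta$. We may also assume that $\theta\neq1$ on $G'$. Then $G'$ is anisotropic. This cannot happen in case (3), so we are in case (4).

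Suppose that $\theta$ exchanges two geometric simple factors. Then $G'=\mathrm{Res}_{E/F}(G_{1,E})$, where $G_1=G'^{\,\theta}$ and $E$ is a quadratic \'etale algebra. We have $G_1=\PGL_1(D)$ for a division algebra $D$. The $G'(F)$-orbits on the $F$-points of the symmetric space correspond to the central simple algebras $D'$ with $D'_E\cong D_E$. If $E$ is split, then $D'\cong D$. If $E$ is a field, then $D_E$ is a division algebra, so $\deg D$ is odd, and again $D'\cong D$. There is thus a single orbit, and we can arrange that $s'=1$.

Otherwise $G'=\PGL_1(D)$. A $p$-adic division algebra of degree at least $3$ is not isomorphic to its opposite, so $\theta$ is inner. It is conjugation by a noncentral element with central square. Thus $\deg D=2m$, and the flats have dimension $m$. If $m\leq2$, we move $y$ to a regular point and use (T2).

We show that $m\geq3$ is impossible. By the tables of \cite{Ti}, the absolutely simple factor of $G$ giving rise to $G'$ would be $\PGL_r(D)$ for some $r$. On this factor $\theta$ is conjugation by an element $j$ with $j^2=c\in F^\times$. The Levi subgroup is the stabilizer of a decomposition of $D^r$ into blocks, and $j$ preserves the block of $D$-dimension one that corresponds to $G'$. If $c$ were a square, $j$ would act on that block by a scalar, and $\theta$ would be trivial on $G'$. So the eigenvalues $\pm\sqrt c$ of $j$ are Galois conjugate, and both have multiplicity $rm\geq3$. This gives an exceptional factor, contrary to (4). The claim is proved.

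\emph{Step 3: return to $G$.}
Let $A$ be the maximal $\theta$-split subtorus of the preimage of $A'$ in $M$. It is a flat of $M$. It contains the torus chosen in Step 1, so it is also a flat of $G$.

Choose $a\in A(\overline{F})$ such that $a^2$ maps to $s'$. The element $a^{-1}sa^{-1}=(a^{-1}q)\,\theta(a^{-1}q)^{-1}$ is central in $M$. By (S1) it lies in every flat of $M$. Hence $s\in A(F)$.

Choose a base $\Delta$ of $\Phi$ on which $\lambda$ is nonnegative. The character group of $\ker(A\to A')$ is free on the classes of the simple roots which are positive on $\lambda$. Any other such base is conjugate to $\Delta$ under the Weyl group of $(M,A)$, which acts trivially on this character group. So the Galois group permutes these classes, and the kernel is quasi-trivial. By (T3), $s\in RA(F)$.
\end{proof}

\subsection{Good reduction}

\begin{lemma}\label{reflection}
Let $T$ be a torus over a $p$-adic field $F$, with $p$ odd. Suppose that the image of the inertia group in $\Aut(X_*(T))$ is trivial or is generated by a reflection $r$. Then every element $s$ of the maximal compact subgroup of $T(F)$ is $R$-trivial.
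\end{lemma}

\begin{proof}
The unramified case follows from (T2). In the other case, $T$ becomes unramified over a quadratic extension. By (T1), (T2) and corestriction, $T(F)/R$ is killed by $2$.

Write $s=s_1s_2$, where $s_1$ has finite order prime to $p$ and $s_2$ lies in a pro-$p$ subgroup. Then $s_2$ is a square, so it is $R$-trivial. The values of characters at $s_1$ are fixed by inertia, so $s_1$ lies in the fixed subgroup $T^r$. As $r$ commutes with the Galois action, $T^r$ is defined over $F$. Its identity component $T^+$ is unramified. If $T^r=T^+$, we conclude by (T2).

Every lattice for a group of order two is a sum of trivial, sign and regular lattices. So if $T^r$ is disconnected, then $X_*(T)$ is the sum of its two eigenlattices. In this case $T=T^+\times T^-$ with $\dim T^-=1$, and (T2) applies to both factors.
\end{proof}

We now return to a symmetric space over $K$, with $\theta\in X(K)$. We fix a projective model of $\Xb$ over the ring of integers of $K$. Closed subsets are extended to the model by taking closures.

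\begin{proposition}\label{good}
There is a closed subset $Z\subset\Xb$, defined over $K$, with the following properties.
\begin{enumerate}
\item The set $Z$ contains no regular point and no geometric $G$-orbit, and $Z\cap X$ has codimension at least two in $X$.
\item For almost all $v$, every regular point of $X(K_v)$ whose reduction avoids $Z$ lies in $\Omega(K_v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a flat $A_0$ over $K$. Let $Z_B\subset B$ be the image of the union of the subgroups $A_0^w$, where $w\in W$ is neither the identity nor a reflection. It is closed of codimension at least two. Let $Z$ be the complement of
\[
\Xb^\circ\cup\chi^{-1}(B\smallsetminus Z_B).
\]
Then (1) follows from Lemma \ref{infinity} and (S3).

We discard finitely many places. We may then assume that $v$ is odd, that $A_0$ is unramified at $v$, and that the following maps extend to models over $\mathcal{O}_v$: the morphism $\Xb^\circ\to\mathcal{A}$, the finite \'etale cover $H/Z_H(A_0)\to\mathcal{A}$, the morphism $\chi$, and the finite map $A_0\to B$. Let $y=s\theta$ be a point as in (2), and let $A$ be its flat.

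Suppose that $y$ reduces into $\Xb^\circ$. Then $A$ is an integral point of $\mathcal{A}$, so it lifts to $H/Z_H(A_0)$ over an unramified extension. Hence $A$ is unramified, and $s\in RA(K_v)$ by (T2).

Otherwise $\chi(y)$ is an integral point of $B\smallsetminus Z_B$. Conjugate $A$ to $A_0$ by an element of $H(\overline{K_v})$, and let $s_0$ be the image of $s$. Then $s_0$ is integral, because $A_0\to B$ is finite. An element $\iota$ of the inertia group acts on $X_*(A)\cong X_*(A_0)$ by some $w_\iota\in W$, and $s_0=w_\iota(\iota(s_0))$. Thus $w_\iota$ fixes the reduction of $s_0$. By the definition of $Z_B$, each $w_\iota$ is the identity or a reflection. A product of two distinct reflections is neither, so Lemma \ref{reflection} applies.
\end{proof}

\section{Local--global principle}

In this section we prove Theorem \ref{hasse} and deduce the other results of the introduction.

\subsection{Avoiding codimension two}

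\begin{lemma}\label{sieve}
Let $C\subset\PP^N_K$ be closed of codimension at least two. There is a finite set of places $\Sigma_0$ with the following property. Let $\Sigma\supset\Sigma_0$ be finite, and let $\mathcal{N}_v\subset\PP^N(K_v)$ be nonempty open sets for $v\in\Sigma$. Then some $w\in\PP^N(K)$ lies in every $\mathcal{N}_v$ and has reduction outside $C$ at every $v\notin\Sigma$.
\end{lemma}

\begin{proof}
Fix a $K$-point $w_0\notin C$. Let $\Sigma_0$ consist of the archimedean places and the places where $w_0$ reduces into $C$. The lines joining $w_0$ to $C$ fill a proper closed subset. By weak approximation, there is a $K$-point $w_1\neq w_0$ outside this subset which lies in every $\mathcal{N}_v$.

The line $\ell$ through $w_0$ and $w_1$ avoids $C$. Hence its reduction avoids $C$ outside a finite set of places $\Sigma'$. Take $w\in\ell(K)$ close to $w_1$ at the places of $\Sigma$, and close to $w_0$ at the places of $\Sigma'\smallsetminus\Sigma$.
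\end{proof}

\subsection{Proof of Theorem \ref{hasse}}\label{mainproof}
Let $y\in X(K)$ lie in $f_\theta(U_\theta(K_v))$ for every $v$. By \eqref{localimage}, the orbit $G(K_v)*y$ meets $\Omega(K_v)$ for every $v$.

\emph{Step 1: general position.}
Let $\mu\colon V^3\to G$ be the product of three copies of $\nu$. We view $V^3$ as an open subset of some $\PP^N$. The map $w\mapsto\mu(w)*y$ extends to a morphism $\varphi\colon O\to\Xb$, where $O\subset\PP^N$ is open with complement of codimension at least two.

For general $a\in G$, the preimage of $Z$ under $a*\varphi$ has codimension at least two. Indeed, on $\varphi^{-1}(X)$ this is Kleiman's dimension count, since $G$ is transitive on $X$. The complement of $\varphi^{-1}(X)$ in $O$ has finitely many geometric components, each of codimension at least one. Choose a point on each of them. A general $a$ moves the images of these points off $Z$, because $Z$ contains no orbit.

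Since $\nu$ is dominant, we can take $a$ to be a norm in $G(K)$. We obtain a morphism
\[
a*\varphi\colon\PP^N\smallsetminus C\longrightarrow\Xb\smallsetminus Z
\]
with $C$ of codimension at least two. It extends to the integral models outside a finite set of places. By Proposition \ref{three}, the open set
\[
\mathcal{N}_v=\{w\in V^3(K_v):(a\mu(w))*y\in\Omega(K_v)\}
\]
is nonempty for every $v$.

\emph{Step 2: auxiliary places.}
Let $E/K$ be a finite extension such that a fixed flat $A_0$ splits over $E$ and $y\in G(E)*\theta$. Over $E$, the map \eqref{cover} for $A_0$ is generically a geometrically connected Galois cover with group $W$. By Hilbert irreducibility, there is a flat $A_1$ over $E$ such that $\Gal(\Kb/E)$ acts on $X_*(A_1)$ through the whole group $W$.

For each conjugacy class of $W$, choose a place of $E$ of degree one over $K$ at which $A_1$ is unramified with Frobenius in that class. By the Chebotarev theorem, we can do this so that the places lie over distinct places $v$ of $K$. At such a place we regard $A_1$ as a flat over $K_v$. We shrink $\mathcal{N}_v$ by requiring the flat of $(a\mu(w))*y$ to be $H(K_v)$-conjugate to $A_1$.

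The new set is open by \eqref{smooth}. It is nonempty, because the open orbit $G(K_v)*y$ contains $\theta$, and so contains regular points $s\theta$ with $s\in RA_1(K_v)$ close to $1$.

\emph{Step 3: the global point.}
Apply Lemma \ref{sieve} with a set $\Sigma$ containing the auxiliary places and the places excluded in Step 1 and in Proposition \ref{good}. We obtain $w\in V^3(K)$ such that the point
\[
(a\mu(w))*y=s\theta
\]
is regular. It lies in $\Omega(K_v)$ for $v\in\Sigma$ by construction, and for $v\notin\Sigma$ by Proposition \ref{good}. Let $A$ be its flat. Then $s\in A(K)$ lies in $RA(K_v)$ for all $v$.

The group $\Gal(\Kb/E)$ acts on $X_*(A)$ through a subgroup of $W$. By Step 2 this subgroup meets every conjugacy class, so it equals $W$. Proposition \ref{generic} now shows that $s$ is a $\theta$-norm over $K$. Finally,
\[
y=(a\mu(w))^{-1}*(s\theta),
\]
and $(a\mu(w))^{-1}$ is a product of four norms. By Lemma \ref{norms} and \eqref{ftheta}, we have $y\in f_\theta(U_\theta(K))$. The converse implication is clear. \qed

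\subsection{Conclusion}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{introsym}]
For (2), take $f=f_\theta$ for any $\theta\in X(K)$, and apply Theorem \ref{hasse} and Proposition \ref{local} over $L$.

For (1), let $\Sigma$ be the finite set of non-archimedean places at which $G$ is not quasi-split. The set
\[
\prod_{v\in\Sigma}G(K_v)\backslash X(K_v)
\]
is finite, by the finiteness of Galois cohomology over local fields \cite[\S\,6.4]{PR}. Choose points $\theta_1,\dots,\theta_n\in X(K)$ representing the image of $X(K)$ in this set. By Theorem \ref{hasse} and Proposition \ref{local}, the families $f_{\theta_i}$ cover $X(K)$.

Now consider a $G$-orbit in $\Xb$ which has a $K$-point. By (W2), it fibres over $G/Q$ for a parabolic $K$-subgroup $Q$, and the fibre $X_Q$ is an adjoint symmetric space. Let $U^-$ be the unipotent radical of a parabolic $K$-subgroup opposite to $Q$. As $G(K)$ is Zariski dense, finitely many $G(K)$-translates of the big cell cover $G/Q$. So the orbit is covered by finitely many open subsets isomorphic to $U^-\times X_Q$. Since $U^-$ is an affine space, the result for $X_Q$ finishes the proof.
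\end{proof}

\begin{proof}[Proof of Theorem \ref{introgroup}]
As a symmetric space for $G\times G$, the group $G$ has no exceptional factor. This gives (1). By \cite[Proposition 3.3]{CL}, there is a subvariety $\widetilde{S}\subset\Gb$, isomorphic over $K$ to an affine space, such that $\widetilde{S}(K)$ meets every $G(K)\times G(K)$-orbit in $\Gb(K)$. If $f\colon U\to G$ is as in (1), then
\[
U\times U\times\widetilde{S}\to\Gb,\qquad(u_1,u_2,b)\mapsto(f(u_1),f(u_2))\cdot b
\]
is surjective on $K$-points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{introcurves}]
Let $f\colon U\to X$ be as in Theorem \ref{introsym} (2), with $U\subset\Aff^N$. Let $x_1,\dots,x_n$ be closed points of $X$ with residue fields $L_i$, and lift $x_i$ to $u_i\in U(L_i)$. Choose distinct closed points of $\Aff^1_K$ with residue fields $L_1,\dots,L_n$. By the Chinese remainder theorem, some morphism $\Aff^1_K\to\Aff^N$ sends them to the $u_i$. Its composition with $f$ extends to the required morphism $\PP^1_K\to\Xb$.

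Let $L/K$ be finite. All points of $X(L)$ are $R$-equivalent, since they are values of one family. Given $z\in\Xb(L)$, choose a cocharacter $\lambda$ over $L$ as in (W2). By \cite{BB}, the points $x$ with $\lim_{t\to0}\lambda(t)*x=z$ form an affine space over $L$. Its tangent space at $z$ is the sum of the positive weight spaces, so it maps onto the normal space of the orbit of $z$. Hence this affine space lies in no boundary divisor, and $z$ is $R$-equivalent to a point of $X(L)$. Thus $\Xb(L)/R$ is a point.

In particular, fix $\theta\in X(K)$. Then every closed point of $\Xb$ of degree $d$ is rationally equivalent to $d\,[\theta]$. Therefore $\CH_0(\Xb)=\ZZ$.
\end{proof}

\end{document}
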